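# Rationally connected varieties are symplectically rationally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex projective rationally connected variety has a nonzero genus zero Gromov–Witten invariant with two point insertions. Consequently, rational connectedness is a symplectic deformation invariant of smooth projective varieties in every dimension, as conjectured by Kollár.

## 1. Introduction

Two smooth complex projective varieties are *symplectic deformation equivalent* if a diffeomorphism identifies the deformation classes of their Kähler forms. Kollár [Ko2] and Ruan [Ru] proved that uniruledness is invariant under this relation. Kollár conjectured the same for rational connectedness [Ko2, Conjecture 4.2.7]. The best previous results cover:

- threefolds (Voisin [Vo] under additional hypotheses, Z. Tian [Ti1] in general);
- fourfolds with $b_2=2$, and Fano fourfolds of pseudo-index at least two (Tian [Ti2]);
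- homogeneous spaces and low degree complete intersections in them (Starr [St]);
- toric varieties (Tausik [Ta]).

We prove the conjecture in general. We deduce it from the following stronger statement, which is [Ti3, Conjecture 1.1] and is also posed as a question in [St].

**Theorem A.** *Let $X$ be a smooth projective rationally connected variety of positive dimension. There are $k\ge1$, a curve class $\beta$, classes $\gamma_i\in H^{\rm ev}(X;\mathbb Q)$ and a class $I\in H^*(\overline M_{0,k+2};\mathbb Q)$ such that*
$$\langle \mathrm{pt},\mathrm{pt},\gamma_1,\dots,\gamma_k;I\rangle_{0,\beta}\neq0 .$$

**Theorem B.** *A smooth projective variety that is symplectic deformation equivalent to a rationally connected one is rationally connected.*

As in [Ti3] and [St], Theorem A allows a class $I$ pulled back from the moduli space of curves. We do not claim that one can take $I=1$.

### Method and credit

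Tonkonog [To], building on Cieliebak and Mohnke [CM], turns descendants of the point class into curve counts by perturbing the equation on an annulus in the domain. He then stretches a neck to factor these counts into local pieces. We follow him in studying point descendants, and two of our steps loosely resemble his. Our perturbation is a holomorphic regluing of the target over an annulus, so it preserves positivity of intersections. Our neck is stretched in the domain rather than the target.

This lets us deform the virtual class to a class whose point descendants are volumes of spaces of free rational curves (§§2–4). If all invariants with two point insertions vanished, the volume of pairs of curves that meet would be negligible compared with the volume of all pairs (§§5–6). Rational connectedness rules this out.

We also use Givental's graph spaces and polynomiality argument [Gi], and Drinfeld's Newton method for arcs [Dr]. The view of point descendants as equivariant volumes comes from Braverman's work on flag varieties [Br]. Estimates in the spirit of §5 occur in Iritani's work [Ir].

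### Notation and reduction

Let $X\subset\mathbb P^m$ be smooth and connected, of dimension $n\ge1$, with hyperplane class $h$. Let $Y\subset\mathbb C^{m+1}\setminus0$ be its punctured cone. Put $H=H^{\rm ev}(X;\mathbb C)$, with Poincaré pairing $(\,,)$ and inverse tensor $\Delta\in H\otimes H$. The variable $Q$ records the degree $e=h\cdot\beta$, and $\theta=Q\partial_Q$. Constants $C$ do not depend on $e$.

For $e\ge0$, $k\ge1$ and rational classes $\gamma_i\in H$, define a self-adjoint operator $O$ on $H$ by
$$(O\alpha,\alpha')=\sum_{h\cdot\beta=e}\langle\alpha,\alpha',\gamma_1,\dots,\gamma_k\rangle_{0,\beta}.$$
These operators are the Taylor coefficients of the big quantum product $*_\tau$.

**Theorem C.** *If $X$ is rationally connected, no isotropic subspace $M\subset H$ contains $\mathrm{pt}$ and is preserved by all the operators $O$.*

*Proof of Theorems A and B from Theorem C.* Apply Theorem C to the span of the vectors $O_1\cdots O_p\mathrm{pt}$. By self-adjointness, some number $(O_1\cdots O_p\mathrm{pt},\mathrm{pt})$ with $p\ge1$ is nonzero.

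Let $I$ be the class of the following stratum. It parametrizes chains of $p$ components, with the two points on the end components. The $i$th component carries the insertions of $O_i$ and $k_i$ copies of $h$. By the splitting and divisor axioms, the resulting invariant of total degree $e$ is a sum of numbers as above over $e_1+\dots+e_p=e$, weighted by $\prod e_i^{k_i}$. Polynomials separate these finitely many tuples, so some choice of the $k_i$ gives a nonzero invariant. This proves Theorem A.

Such invariants are symplectic deformation invariants [Si]. On any smooth projective variety, their nonvanishing forces any two points to be joined by a chain of rational curves. This implies rational connectedness [Ko1, IV.3.10]. ∎

### Standard facts

We use Borel–Moore homology with complex coefficients, equivariant for a compact torus. We write $b^!$ for the Gysin map to the zero locus of a section $b$. We use the following facts.

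1. Sections of a holomorphic submersion over a proper family of nodal curves form a complex space. It has a relative perfect obstruction theory given by $R\pi_*E$, where $E$ is the pulled back vertical tangent bundle. A resolution $E_0\to E_1$ determines a pure-dimensional cone in $E_1$. Its intersection with the zero section is the virtual class, which commutes with Gysin base change. See [BF], and [Pa, Appendix A] for the analytic setting. The cycles in these constructions are canonical, so the statements hold equivariantly.
2. A holomorphic vector field on a complex space, reduced or not, has a local flow [Ka].
3. Every map $\mathbb P^1\to X$ through a very general point is free. If $X$ is rationally connected, any two points lie on a very free curve [Ko1, II.3.11, IV.3.9].
4. If an affine algebraic set is defined in $k$ variables by equations of degree at most $\delta$, the degrees of its components sum to at most $\delta^k$. Linear projections and flat limits under linear scalings do not increase degree.

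## 2. A family of fundamental classes

### 2.1. Graph spaces

For small $t_1,\dots,t_{l-1}$, the equations $u_i=t_iu_{i+1}$ define a curve $B\subset(\mathbb P^1)^l$. It is a chain of rational curves with one node for each vanishing $t_i$. Its *ends* are $(0,\dots,0)$ and $(\infty,\dots,\infty)$. We declare each end to be either *marked* or *open*.

Let $\mathcal M=\mathcal M_e$ be the stack of genus zero stable maps $(f,\rho):\mathcal C\to X\times B$ such that:

- $f$ has degree $e$, and $\rho$ has degree one onto each component of $B$;
- there is one marked point over each marked end;
- $\rho$ is an isomorphism over each open end.

A *bubble point* is a point of $B$ over which $\rho$ is not an isomorphism. By stability, $f$ has positive degree on the fibre over a bubble point.

Each $t_i$ plays one of three roles. It may be *frozen* at a nonzero value. It may vary freely; at most one does, and we call it $t$. Finally, it may be a *neck parameter*: it varies, but we allow no bubble points in a fixed neighbourhood of its node. Let $T$ be the compact torus of rotations of the $u_i$ that preserve the frozen and neck parameters.

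Replacing $f$ by the line bundle $\mathcal N=f^*\mathcal O(1)$ maps $\mathcal M$ to the smooth Artin stack $\mathfrak P$ of such curves with a nef line bundle. Over $\mathfrak P$, the stack $\mathcal M$ parametrizes sections $F$ of the target
$$Y\otimes\mathcal N\subset\mathcal N^{\oplus(m+1)}.$$
Here $E=f^*\mathcal A$, where $\mathcal A=TY/\mathbb C^*$ is the extension of $TX$ by the Euler field. The virtual class is the usual one.

For each $i$ there is a canonical homomorphism [Gi]
$$\sigma_i:\mathcal N\otimes\ell_i\longrightarrow u_i^*\mathcal O(e),$$
where $\ell_i$ is a line bundle on $\mathfrak P$. Its divisor is the sum of the subtrees contracted by $u_i$, weighted by their $\mathcal N$-degrees. It is generically invertible on the component that maps isomorphically under $u_i$.

Near an open end $u=\infty$ we therefore have an expansion
$$\widetilde F=u^{-e}\sigma F=\hat x+a_1u^{-1}+\dots+a_eu^{-e},\tag{1}$$
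where $\hat x$ spans the line $x=f(\infty)$. The $a_j$ define a map to the vector bundle
$$Z_e=\bigoplus_{j=1}^e\mathcal O_X(1)^{\oplus(m+1)}.$$
If the tangent line at $u=0$ has weight $z$, the $j$th summand has weight $jz$.

### 2.2. Perturbation on annuli

Choose $\kappa\ge1$ and homogeneous polynomial vector fields $V_1,\dots,V_r$ of degree $\kappa+1$ that are tangent to $Y$ and span $TY$. Up to twisting by $\ell_i$, the fields $\sigma_i^\kappa V_j$ define maps $u_i^*\mathcal O(-\kappa e)\to\rho_*E$.

For $\xi\in\mathcal M$, let $\Lambda_\xi\subset\rho_*(E|_\xi)$ be the image of
$$\bigoplus_{i,j}u_i^*\big(\mathcal O(-\kappa e)(-[0]-[\infty])\big).$$
It agrees with $\rho_*(E|_\xi)$ away from finitely many points.

A *thickening* is given by two pieces of data:

- finitely many disjoint round annuli in the regions $1/2<|u_i|<2$;
- an equivariant family of vertical vector fields on the target over these annuli, depending linearly on a point $b$ of a vector bundle on $\mathfrak P$.

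The fields need only be defined near the sections under consideration. Cut the target along the annuli and reglue it by the time-one flows. After shrinking the annuli, this gives a submersion for small $b$, near any compact family of sections.

Let $\widetilde{\mathcal M}$ be the analytic Deligne–Mumford stack of its sections. Thus $\mathcal M=\{b=0\}\subset\widetilde{\mathcal M}$. We always work near a compact invariant subset of $\mathcal M$.

At $\xi\in\mathcal M$, each $b$-direction gives a Čech cocycle on the annuli. Call the thickening *adequate* if, for every $\xi$, these cocycles take values in $\Lambda_\xi$ and span $H^1(B,\Lambda_\xi)$. The *standard thickening* uses, on one annulus for each $i$, the fields
$$\sum_j\sum_{|p|\le k}b_{ijp}\,u_i^p\,\sigma_i^\kappa V_j.\tag{2}$$
It is adequate for $k\ge\kappa e$, because the monomials $u^p$ with $-\kappa e\le p\le0$ span $H^1(\mathbb P^1,\mathcal O(-\kappa e)(-[0]-[\infty]))$.

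Let $\varpi$ be the projection from the family of curves $B$ to $\widetilde{\mathcal M}$. Let $D$ be the sum of the open ends.

**Lemma 2.1.** *Consider an adequate thickening with parameters $b$, possibly combined with another thickening with parameters $b'$. The following hold near $\mathcal M$, in a smooth chart of $\mathfrak P$.*

*(a) The Kodaira–Spencer classes of the $b$-directions generate $R^1\varpi_*(\rho_*E(-D))$.*

*(b) $\widetilde{\mathcal M}$ is locally a product over the parameters $b'$, over the neck parameters, and over the evaluations at the open ends. These product decompositions preserve $t$ and the bubble points.*

*(c) The locus without bubble points is smooth over $\mathfrak P$, of the expected dimension.*

*Proof.* (a) Since $\varpi$ has one-dimensional fibres, $R^1\varpi_*$ commutes with passage to fibres. For $\xi\in\mathcal M$, the map
$$(\rho_*E(-D))\otimes\mathbb C(\xi)\to\rho_*(E|_\xi)(-D)$$
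is an isomorphism away from the bubble points. Its source therefore has the same $H^1$ as its image $\Lambda'$.

In any one chart of the reglued target, the $\sigma_i^\kappa V_j$ give sections of $\rho_*E$ over a neighbourhood of $\xi$. Hence $\Lambda_\xi\subset\Lambda'$, with quotient of finite length. So $H^1(\Lambda_\xi)\to H^1(\Lambda')$ is onto, and Nakayama's lemma applies.

(b) We lift coordinate vector fields. For a $b'$-direction, the obstruction is represented by a cocycle on the annuli, so it comes from $R^1\varpi_*\rho_*E$.

For a neck parameter, keep the curve and its line bundle unchanged near the bubble points. The section then extends to first order over small Stein subsets of $B$. So this obstruction also comes from $R^1\varpi_*\rho_*E$, which is a quotient of the sheaf in (a).

The obstruction to prescribing the variation at $D$ lies in the sheaf in (a) itself.

In all three cases, adding a combination of $b$-directions kills the obstruction. The flows of the resulting vector fields give the product decompositions.

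(c) Here $R^1\varpi_*\rho_*E=R^1\pi_*E$, so the $b$-directions span all obstructions. ∎

### 2.3. The classes

Take an adequate thickening, and write the cone in $E_1$ over $\widetilde{\mathcal M}$ as a cycle $\sum m_i[\mathfrak C_i]$. Let $\nu_i$ be the number of bubble points at a general point of $\mathfrak C_i$. For a variable $s$, define
$$[\mathcal M]^s=b^!\,0_{E_1}^!\sum_i s^{\nu_i}m_i[\mathfrak C_i].$$
Let $\mathcal M^\flat\subset\widetilde{\mathcal M}$ be the closure of the locus without bubble points.

**Proposition 2.2.**

*(a) The class $[\mathcal M]^s$ is independent of the adequate thickening.*

*(b) $[\mathcal M]^1=[\mathcal M]^{\rm vir}$ and $[\mathcal M]^0=b^![\mathcal M^\flat]$.*

*(c) The class commutes with Gysin restriction to a value of a neck parameter. At the value zero, it is the pullback, by the diagonal of $X$, of the product of the classes of the two subchains. Here the node becomes an open end of each subchain.*

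*The same statements hold if the bubble points are confined to disjoint discs and each disc has its own variable $s$.*

*Proof.* Suppose $\widetilde{\mathcal M}$ is locally a product over a parameter as in Lemma 2.1(b). Embed it locally in a manifold that is smooth over the base. The lifted vector fields extend to this manifold and preserve the ideal of $\widetilde{\mathcal M}$. Their flows trivialize the pair, and hence the normal cone. So the cone of a fibre is the transversal restriction of the cone, branch by branch, with the same $m_i$ and $\nu_i$.

For (a), shrink the annuli of two thickenings until they are disjoint, and combine the thickenings. Apply the observation to $b'$ and then to $b$.

For (c), apply it first to the neck parameter. Use (2) with $k$ large. At the value zero, $\widetilde{\mathcal M}$ is then the fibre product over $X$ of adequate thickenings for the two subchains. Indeed, each $\sigma_i$ restricts to the corresponding map for the subchain, up to a power of $u_i$. Now apply the observation to the two evaluation maps.

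The first identity in (b) is base change for virtual classes. By Lemma 2.1(c), the components with $\nu_i=0$ add up to $E_1|_{\mathcal M^\flat}$, which gives the second. ∎

## 3. Comparison with Gromov–Witten theory

We use two basic cases.

**The one-sided case.** Take $l=1$, with $u=0$ marked and $u=\infty$ open. The map $\mathcal M_e\to Z_e$ is proper, and the fixed locus is the preimage of the zero section. Pushforward to $X$ is defined by localization: push to $Z_e$, restrict to the zero section, and divide by $\prod_{j=1}^e(h+jz)^{m+1}$.

For a formal variable $\tau\in H$, put $\mu(\tau)=\pi_*f^*\tau$ and
$$L(s,\tau;z)\alpha=\exp(\tau/z)\sum_eQ^e\,\mathrm{ev}_{\infty*}\Big(\mathrm{ev}_0^*\alpha\cdot \exp\mu(\tau)\cap[\mathcal M_e]^s\Big).$$
Thus $L\in\mathrm{End}(H)[s,z^{\pm1}][[Q,\tau]]$, and $L|_{Q=0}=\exp(\tau/z)$. Since $\mu(h)=e$,
$$z\partial_hL=(z\theta+h\cup)L.\tag{3}$$
Write $L_0(z)=L(0,0;z)$.

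For $s=1$, virtual localization [GP] gives the usual fundamental solution [Gi]:
$$(L(1,\tau;z)\alpha,\alpha')=(\alpha,\alpha')+\sum_{e,k}\frac{Q^e}{k!}\Big\langle\alpha,\tau^{\otimes k},\frac{\alpha'}{z-\psi}\Big\rangle_{0,e}.$$
Indeed, on the fixed locus $\exp(\tau/z+\mu(\tau))=\exp\pi_*(f^*\tau\cdot\rho^*[0]/z)$, which amounts to adding marked points over $0$. In particular,
$$z\partial_\gamma L(1,\tau)=L(1,\tau)\circ(\gamma*_\tau).\tag{4}$$

**The nodal case.** Take $l=2$, with both ends open and $t$ varying freely. Put $u=u_1$ and $v=1/u_2$, so that $uv=t$. Let the two branches at the node have tangent weights $z$ and $w$. The fibre $t=0$ maps properly to $Z_e\times Z_e$. Using evaluation at the two ends, define
$$W(z,w)=\sum_eQ^e\,\mathrm{ev}_*\,t^![\mathcal M_e]^0\ \in\ (H\otimes H)[z^{\pm1},w^{\pm1}][[Q]].$$
We discard the odd Künneth components.

Call a series *regular* if each coefficient is a polynomial in the equivariant parameters.

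**Proposition 3.1.** *Let $\partial$ be $\partial_s$ or a derivative in $\tau$.*

*(a) $(L(z)\alpha,L(-z)\alpha')$ and $(z\partial L(z)\alpha,L(-z)\alpha')$ are regular.*

*(b) $(W(z,w),L_0(-z)\alpha\otimes L_0(-w)\alpha')$ is regular.*

*(c) $W(z,-z)=\Delta$.*

*Proof.* (a) Take $l=2$ with both ends marked and $t_1$ frozen. Then $B\cong\mathbb P^1$ and $\mathcal M$ is compact. Call the ends $0$ and $\infty$, with tangent weights $z$ and $-z$. The integral of $\mathrm{ev}_0^*\alpha\cdot\mathrm{ev}_\infty^*\alpha'\cdot\exp\mu(\tau)$ over $[\mathcal M]^s$ is regular.

Fixed maps are constant on $B$ and have bubbles only at the ends. Near them we may treat $t_1$ as a neck parameter. The fixed locus of this family is the product of a compact space with the $t_1$-disc. By Proposition 2.2(c), we may compute the localized integral at $t_1=0$, where it factors. Summing over $e$ gives $(L(z)\alpha,L(-z)\alpha')$.

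For $\partial=\partial_\gamma$, insert in addition $\pi_*(f^*\gamma\cdot\rho^*[0])$. On the fixed locus this equals $\gamma+z\mu_0(\gamma)$, where $\gamma$ is evaluated on the constant component and $\mu_0$ is the contribution of the bubble over $0$. This replaces $L(z)$ by $z\partial_\gamma L(z)$.

For $\partial=\partial_s$, let $\mathfrak C_i^\bullet\subset E_1\times B$ be the closure of the set of pairs consisting of a general point of $\mathfrak C_i$ and one of its bubble points. It is analytic, and finite of degree $\nu_i$ over $\mathfrak C_i$. Use the cycle $\sum_{\nu_i>0}s^{\nu_i-1}m_i[\mathfrak C_i^\bullet]$, cap with $[0]\in H_T^2(B)$, and push forward.

Near the fixed locus, the bubble points lie in two discs, on which $[0]$ restricts to $z$ and to $0$ respectively. A branch with $\nu^0$ bubble points in the first disc and $\nu^\infty$ in the second thus gets weight $z\nu^0s^{\nu^0+\nu^\infty-1}$. This replaces $L(z)$ by $z\partial_sL(z)$.

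(b) Take $l=4$ with both ends marked, $t_2=t$, and $t_1,t_3$ frozen. Integrate the two evaluation classes over $t^![\mathcal M]^0$, which lives on a compact space. Localize, and let $t_1,t_3$ go to zero as in (a).

(c) The term $e=0$ is $\Delta$. Let $e>0$ and restrict to the circle $z+w=0$. This circle has no fixed points with $t\neq0$, since such a map would be constant and have no bubbles. Its fixed locus is therefore the compact fixed locus of $T$, and the localized pushforward of $[\mathcal M]^0$ is defined. Applying $t^!$ multiplies this pushforward by the weight of $t$, which is zero. ∎

Put $S(z)=L(-z)^*L(z)$. It is regular and equals the identity modulo $Q$, and
$$L(z)^{-1}=S(z)^{-1}L(-z)^*.\tag{5}$$
By Proposition 3.1(a), $z\partial L=LA_\partial$ with $A_\partial$ regular.

**Proposition 3.2.** *There are $\tau(Q)\in QH[[Q]]$ and a regular matrix $R\equiv\mathrm{id}\pmod Q$ such that*
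$$L_0(z)=L(1,\tau(Q);z)\,R(z).$$

*Proof.* The derivatives commute, so the matrices $\bar A_\partial=A_\partial|_{z=0}$ commute. At $Q=0$ we have $\bar A_\gamma=\gamma\cup$ and $\bar A_s=0$. Hence $\gamma\mapsto\bar A_\gamma1$ is invertible over $\mathbb C[s][[Q,\tau]]$.

There is thus $\zeta\in QH[s][[Q,\tau]]$ with $\bar A_s1=\bar A_\zeta1$. Since $1$ is a cyclic vector for these commuting matrices, $\bar A_s=\bar A_\zeta$. Therefore
$$(\partial_s-\partial_\zeta)L=LA',$$
with $A'$ regular and divisible by $Q$.

Solve $d\tau/ds=-\zeta$ with $\tau|_{s=0}=0$, order by order in $Q$. The coefficients are polynomials in $s$. Along this solution $L=L_0U(s)$, where $dU/ds=UA'$ and $U(0)=\mathrm{id}$. Take $R=U(1)^{-1}$. ∎

## 4. Positivity

In both basic cases, use the standard thickening with $k=\kappa e$. There is a map
$$\Phi:\widetilde{\mathcal M}\to\mathcal V$$
to a vector bundle over $X\times X$, defined as follows. The base point is given by evaluation at the two ends. The fibre coordinates are the first $e$ Taylor coefficients in (1) at each open end, the parameters $b$, and $t$ if present.

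The bundle $\mathcal V$ is a sum of $O(e)$ line bundles from a fixed finite list, with weights of size $O(e)$. The preimage of its zero section is the compact fixed locus. After shrinking, $\Phi$ is therefore proper over a neighbourhood of the zero section. Put
$$Z^\flat=\Phi_*[\mathcal M^\flat].$$
The coefficients of $L_0$ and $W$ are computed from the Gysin restriction of this effective cycle to $b=t=0$. In the one-sided case, all references to $t$ are to be omitted.

The remaining coordinates $a_j$ have positive weights. So the components of $|Z^\flat|\cap\{b=t=0\}$ are germs of algebraic cones. Call such a component *dominant* if evaluation at the open ends maps it onto $X$ (in the one-sided case) or onto $X\times X$ (in the nodal case).

**Lemma 4.1.** *Fix the curve class $\beta$, and put $d=c_1(X)\cdot\beta$. Every dominant component $\Gamma$ has the expected dimension $n+d$. In the one-sided case, its general point comes from a map without bubbles.*

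*Proof.* We have $\dim\Gamma\ge n+d$ by counting equations.

*Step 1: a test family.* Resolve $\mathcal M^\flat$ locally, so that the preimages of $\Gamma$, of the bubble locus and of $\{t=0\}$ form a normal crossings divisor. At a general point of a component dominating $\Gamma$, we obtain a map to $\mathcal M^\flat$ from a polydisc with coordinates $(\epsilon,\eta)$ such that:

- $\{\epsilon=0\}$ maps submersively to the smooth locus of $\Gamma$;
- there are no bubbles for $\epsilon\neq0$;
- in the nodal case, $t$ is a power of $\epsilon$.

Trivialize $\ell_1$, and now write $F$ for $\sigma_1F$. On each chart of the reglued target, $F$ is a holomorphic function of $(u,\epsilon,\eta)$, or of $(u,v,\epsilon,\eta)$, with values in $\overline Y$. It has no zeros for $\epsilon\ne0$. In the nodal case, trivialize $\ell_2$ so that $\sigma_2/\sigma_1$ is a power of $\epsilon$.

Fix a general $\eta_0$. Over the $\epsilon$-disc the curves $B$ form a normal surface. On it let $\mathcal E=(\rho_*E)^{\vee\vee}$. The Euler field and the derivatives $\partial_{\eta_j}F$ define sections of $E$ on each chart, away from finitely many points. Along the second component of a nodal fibre this follows by using $\sigma_2$ instead of $\sigma_1$. By reflexivity these sections extend to $\mathcal E$.

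In the one-sided case, replace $\mathcal E$ by the subsheaf of sections whose value at $u=0$ extends over $\epsilon=0$ as a section of $\mathrm{ev}_0^*TX$. This subsheaf has finite colength. It contains the sections just constructed, and it also contains $\partial_\epsilon F$.

*Step 2: the dimension.* The sheaf $\mathcal E$ is flat over the $\epsilon$-disc, so $\mathcal E_0=\mathcal E/\epsilon\mathcal E$ has Euler characteristic $d+n+1$. Since $b$ vanishes identically on $\{\epsilon=0\}$, the local sections $\partial_{\eta_j}F$ glue to global sections of $\mathcal E_0$.

By dominance, these sections and the Euler field generate $\mathcal E_0$ at each open end. So they generate it generically on each component of $B$. As $H^1(B,\mathcal O)=0$, it follows that $H^1(\mathcal E_0)=0$. Hence the target of the linear map
$$\langle\partial_{\eta_j}\rangle\longrightarrow H^0(\mathcal E_0)/\langle\text{Euler field}\rangle\tag{6}$$
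has dimension $n+d$.

A vector in the kernel of (6) does not move the evaluations or the coordinates $a_j$. Therefore $\dim\Gamma\le n+d$. So equality holds, and (6) is surjective.

*Step 3: no bubbles in the one-sided case.* A generically generated coherent sheaf on $\mathbb P^1$ is globally generated. By Nakayama's lemma, $\mathcal E$ is thus generated near $\epsilon=0$ by $F$ and the $\partial_{\eta_j}F$.

Suppose there is a bubble point $p(\eta)$ at $\epsilon=0$ for general $\eta$. There $F$ vanishes to some constant order $k\ge1$. Choose a coordinate $F_0$ of exactly this order, and let $g$ be its Weierstrass polynomial in $u$. Weierstrass division gives
$$F=gF'+\epsilon^cF'',\qquad c\ge1,\quad \deg_uF''<k,\quad F''_0=0,$$
where $F'_0$ is a unit. The remainder is nonzero because $F$ has no zeros for $\epsilon\neq0$. Taking $c$ maximal and $\eta_0$ general, we have $F''\not\equiv0\pmod\epsilon$ at $\eta_0$.

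Modulo $(g,\epsilon^c)$,
$$F\equiv0,\qquad\partial_{\eta_j}F\equiv(\partial_{\eta_j}g)F',\qquad\partial_\epsilon F\equiv(\partial_\epsilon g)F'+c\,\epsilon^{c-1}F''.$$
Since $\partial_\epsilon F$ lies in $\mathcal E$, the vector $\epsilon^{c-1}F''$ is a multiple of $F'$ modulo $(g,\epsilon^c)$. The zeroth coordinate shows that this multiple is zero. This contradicts $\deg_uF''<k$ and $F''\not\equiv0\pmod\epsilon$. ∎

### Volumes

Let $\bigoplus\mathcal V_i$ be a sum of equivariant line bundles over a projective variety with trivial action. Take successive flat limits under the scalings of the summands. This deforms any invariant effective algebraic cycle to one of the form
$$\sum_I\Big(\bigoplus_{i\in I}\mathcal V_i\Big)\Big|_{R_I},\qquad R_I\text{ an effective cycle on the base}.\tag{7}$$
If the bundles are trivial with weights $j_iz$ and all $j_i>0$, the localized pushforward is $\sum_I[R_I]/\prod_{i\in I}j_iz$. This is an effective cycle class for real $z>0$.

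When the base is a point, we call this number the *volume*. It is positive for every nonzero effective cycle. Cutting properly by a coordinate hyperplane of weight $jz$ multiplies it by $jz$. Cutting successively, and leaving unchanged the components already contained in the hyperplane, gives the following.

$(*)$ *If all weights satisfy $0<jz\le1$, the volumes of the irreducible components of the intersection of a cycle with a coordinate subspace sum to at most the volume of the cycle.*

Define
$$p(z)\alpha=(L_0(z)\alpha,\mathrm{pt}),\qquad G(z)=p(z)1,\qquad U(z)=(W(z,z),\mathrm{pt}\otimes\mathrm{pt}).$$
A subscript $e$ denotes the coefficient of $Q^e$. Note that $G_0=1$.

**Proposition 4.2.** *For real $z>0$ with $ez\le1$:*

*(a) $G_e(z)\ge0$, $U_e(z)\ge0$ and $|p_e(z)\alpha|\le C\|\alpha\|\,G_e(z)$.*

*(b) If $X$ is rationally connected, there is an $e_0$, depending only on $X\subset\mathbb P^m$, such that $U_e(z)\ge(G^2)_{e-e_0}(z)$ for $e\ge e_0$.*

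*Proof.* Compute the pairings with $\mathrm{pt}$ by restricting to a very general pair $x,y\in X$. By Lemma 4.1, the intersection with $b=t=0$ is proper there, so it is an effective cycle.

Maps without bubbles embed in $\mathcal V$. They are distinguished from the others by the fact that their main components have total degree $e$. Those through $x$ and $y$ are free on each component, so $(b,t)$ is a submersion at them. Hence they occur with multiplicity one.

Let $\mathrm{Mor}_e(x)$ be the space of degree $e$ maps with $f(\infty)=x$. Put
$$\mathrm{Nod}_{e_1,e_2}=\{(f_1,f_2)\in\mathrm{Mor}_{e_1}(x)\times\mathrm{Mor}_{e_2}(y):f_1(0)=f_2(0)\}.$$
We conclude that $p_e\alpha$ is the localized integral of $\alpha$ over the closure of the graph of $\mathrm{ev}_0$ on $\mathrm{Mor}_e(x)$. Moreover,
$$G_e=\mathrm{vol}\,\overline{\mathrm{Mor}_e(x)}=\mathrm{vol}\,\overline{\mathrm{Mor}_e(y)},\qquad U_e\ge\sum_{e_1+e_2=e}\mathrm{vol}\,\overline{\mathrm{Nod}_{e_1,e_2}}.$$

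(a) By (7), $p_e$ is integration over an effective real cycle on $X$. So $|p_e\alpha|\le C\|\alpha\|\sum_jp_eh^j$.

For $e>0$, the coordinate $a_e=F(0)$ is a generically nonzero section of $\mathrm{ev}_0^*\mathcal O(-1)$, twisted by the weight $ez$. Its divisor is effective and represents $ez-h$. Hence $p_eh^{j+1}\le ez\,p_eh^j$, which gives (a).

(b) For very free curves of a fixed degree, evaluation at $0$ and $\infty$ has open image in $X\times X$. These images cover $X\times X$, and finitely many suffice. Passing to multiple covers, we find one degree $e_0$ that works for all pairs of points.

Let $(f_1,f_2)\in\mathrm{Mor}_{e_1}(x)\times\mathrm{Mor}_{e_2}(y)$. Attach to $f_1$ at $0$ a very free curve of degree $e_0$, with a marked point mapping to $f_2(0)$. On the resulting curve, the pullback of $TX$ twisted down by $\infty$ and by the marked point has no $H^1$. So the curve can be smoothed with both values fixed.

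Consequently, $\mathrm{Mor}_{e_1}(x)\times\mathrm{Mor}_{e_2}(y)$ lies in
$$\overline{\mathrm{Nod}_{e_1+e_0,e_2}}\ \cap\ \{a_j=0\text{ for }j>e_1\text{ in the first factor}\}.$$
It is open in this intersection, because it is defined there by the absence of base points. By $(*)$,
$$G_{e_1}G_{e_2}\le\mathrm{vol}\,\overline{\mathrm{Nod}_{e_1+e_0,e_2}}.$$
Sum over $e_1+e_2=e-e_0$. ∎

## 5. An exponential estimate

Let $\sum c_e(z)Q^e$ be a series whose coefficients are Laurent polynomials with values in a finite-dimensional space. Call it *tame* if there is a $C$ such that
$$\|c_e(z)\|\le C^N\quad\text{for all integers }N\ge\max(e,1)\text{ and all }|z|=1/N.$$

**Proposition 5.1.** *$L_0(z)$ and $W(z,z)$ are tame.*

*Proof. Step 1: reduction to a degree bound.* Let $\mathfrak K$ be the normal cone of $Z^\flat$ along the zero section of $\mathcal V$. It is algebraic by Chow's theorem, and it has the same equivariant class as $Z^\flat$. We will prove
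$$\deg\mathfrak K\le C^e\qquad(e\ge1)\tag{8}$$
in each chart of a fixed finite affine cover of $X\times X$.

Granting this, degenerate $\mathfrak K$ as in (7). Then $\sum_I\deg R_I\le C^e$. The class to be estimated is
$$\sum_I[R_I]\prod_{i\notin I}c_1^T(\mathcal V_i),$$
divided by $\prod_{j\le e}(h+jz)^{m+1}$ for each open end.

Let $|z|=1/N$ and $e\le N$. Each of the $O(e)$ factors $c_1^T(\mathcal V_i)$ has bounded norm. Since $h$ is nilpotent, the inverse of the denominator has norm at most a fixed polynomial in $N$ times $(N^e/e!)^{2m+2}$. As $N^e/e!\le\exp N$, the total is at most $C^N$.

*Step 2: a second thickening.* Cover $X\times X$ by finitely many sets $X^\circ\times X^\circ$, where $X^\circ$ is affine and carries the following data:

- a linear form normalizing the lifts $\hat x\in Y$;
- a surjective linear map $\Pi:\mathbb C^{m+1}\to\mathbb C^{n+1}$;
- homogeneous equations $\varphi=(\varphi_1,\dots,\varphi_{m-n})$ vanishing on $Y$, whose Jacobian determinant $\delta$ along $\ker\Pi$ has no zeros over $X^\circ$.

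Thus $\Pi|_Y$ is étale over $X^\circ$. Normalize $\widetilde F$ at each open end by its value there.

At a fixed point, the field (2), acting on $\widetilde F$ and projected by $\Pi$, is a $\mathbb C^{n+1}$-valued Laurent polynomial $\Psi(x)b$. The linear map $\Psi(x)$ is onto the space of all such polynomials with a certain range of $O(e)$ exponents. Its entries have bounded degree in $\hat x$.

Let $b'$ range over this space, at each open end. Near the fixed points over $X^\circ\times X^\circ$, define a second thickening on new annuli by
$$\Pi\widetilde F_{\rm inner}=\Pi\widetilde F_{\rm outer}+b'.$$
It is adequate at the fixed points, since it has the same cocycles there as (2). Let $\mathfrak K'$ be its cone, defined like $\mathfrak K$.

*Step 3: $\mathfrak K$ is the pullback of $\mathfrak K'$ by $b\mapsto\Psi b$.* Let $\mathfrak K''$ be the cone for the combined thickening. Specialization commutes with proper pushforward. So each of these cones is the pushforward of the normal cone of the corresponding $\mathcal M^\flat$ along the ideal generated by the fibre coordinates. By Lemma 2.1(b), the Gysin restrictions of $\mathfrak K''$ to $b'=0$ and to $b=0$ are $\mathfrak K$ and $\mathfrak K'$.

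It therefore suffices to show that $\mathfrak K''$ is invariant under translation by $(b,b')=(b_0,-\Psi b_0)$, with all other coordinates unchanged.

At a fixed point $\xi$, this direction lifts to a tangent vector that changes the map only between the two annuli. We claim that this tangent vector extends to a vector field. Subtract from the Kodaira–Spencer cocycle the coboundary of a cochain supported between the annuli, chosen so that the difference vanishes at $\xi$. The difference is then a combination of cocycles with coefficients in the maximal ideal of $\xi$. By Lemma 2.1(a), it can be killed by corrections that vanish at $\xi$. This proves the claim.

For $b_0\ne0$, this vector field has nonzero derivative on one of the fibre coordinates. Its flow splits off that coordinate, both from $\mathcal M^\flat$ and from the ideal. So the fibre over $\xi$ of each branch of the normal cone is invariant under the stated translation. Pushing forward gives the invariance of $\mathfrak K''$.

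Pullback by $\Psi$ adds $O(e)$ variables and equations of bounded degree. It remains to prove (8) for $\mathfrak K'$.

*Step 4: the second thickening is algebraic.* Consider a point of it without bubbles, with $t\ne0$ in the nodal case. On the closed inner disc or annulus $\Omega$, the map is a holomorphic function $F=u^e\widetilde F_{\rm inner}:\Omega\to Y$.

By the gluing rule, $P=\Pi F$ extends to a Laurent polynomial with exponents of size $O(e)$. In the one-sided case it is a polynomial. At the end $u=\infty$,
$$u^{-e}P-b'\equiv\Pi\Big(\hat x+\sum_{j\le e}a_ju^{-j}\Big),\qquad\varphi\Big(\hat x+\sum_{j\le e}a_ju^{-j}\Big)\equiv0\pmod{u^{-e-1}}.\tag{9}$$
In the nodal case there are analogous equations at $v=\infty$, with $u^{-e}P$ replaced by $\lambda P(t/v)$ for some $\lambda\in\mathbb C^*$.

These equations determine $P$ and $\lambda$ from the image under $\Phi$. Indeed, (9) gives the coefficients of $P$ with exponent $\ge0$. The other end gives those of $\lambda P$ with exponent $\le e$, and the coefficient of $u^e$ is nonzero. By étaleness, $P$ determines $F$. Hence $\Phi$ is injective on this locus, and the image cycle is reduced.

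Let $g$ be the monic polynomial whose roots, with multiplicity, are the zeros of $u\,\delta(F)$ in $\Omega$. By the argument principle, $\deg g\le1+e\deg\delta$. Let $\bar F$ be the remainder of $F$ modulo $g^3$. Then
$$\Pi\bar F\equiv P,\quad\varphi(\bar F)\equiv0\pmod{g^3},\qquad u\,\delta(\bar F)\equiv0\pmod g.\tag{10}$$
In the one-sided case, we also have $g(0)=0$, and $\bar F(0)$ spans the line $\mathrm{ev}_0$.

Introduce variables for the quotients in these congruences and for the powers of $t$. Then all these conditions define an algebraic set $\Sigma$ in $O(e)$ variables, by equations of bounded degree.

Conversely, every nearby point of $\Sigma$ comes from a nearby point of the thickening. On the outer charts, use the local inverse of $\Pi$. On $\Omega$, choose $F_1$ close to the original map, with $F_1\equiv\bar F\pmod{g^3}$ and $\Pi F_1=P$ for the new data. Then $\varphi(F_1)/g^3$ is small, and $u\,\delta(F_1)/g$ is a unit.

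Seek a solution of $\varphi(F_1+g^2\chi)=0$ with $\chi:\Omega\to\ker\Pi$. Multiply by $u$ times the adjugate of the Jacobian matrix, and divide by $g^3$. The equation becomes
$$(\text{small})+(\text{unit})\cdot\chi+O(\chi^2)=0.$$
The implicit function theorem gives a small holomorphic solution. The resulting map lies in $Y$ near $\partial\Omega$. By analytic continuation and closeness to the original map, it lies in $Y$ everywhere. It agrees with $\bar F$ modulo $g^2$, so it has the prescribed value at the marked point.

Thus the image cycle is a union of analytic branches of closures of projections of components of $\Sigma$. These have total degree at most $C^e$. The same bound holds for their normal cones, and hence for $\mathfrak K'$. This proves (8). ∎

## 6. Proof of Theorem C

Tame series are closed under sums, products, the substitution $z\mapsto-z$, and $z\theta$. If $g(Q)$ converges and $g(0)=0$, then $\exp(g/z)$ is tame, by Cauchy's estimate.

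By the maximum principle, a *regular* series is tame exactly when
$$\|c_e(z)\|\le C^e\qquad\text{for }e\ge1,\ |z|\le1/e.\tag{11}$$
Two consequences follow. A regular tame matrix equal to the identity modulo $Q$ has a regular tame inverse. A regular tame series that vanishes at $z=0$ remains tame after division by $z$.

By (5) and Propositions 3.1 and 5.1, $L_0^{-1}$ is tame, and
$$\widetilde\Delta(z,w)=\big(L_0(z)^{-1}\otimes L_0(w)^{-1}\big)W(z,w)$$
is regular, with $\widetilde\Delta(z,z)$ tame. By (3), the matrix $A=L_0^{-1}(z\theta+h\cup)L_0$ is also regular and tame.

Suppose now that $X$ is rationally connected, and that $M\ni\mathrm{pt}$ is isotropic and preserved by all the operators $O$.

**Step 1: an invariant subbundle.** The operators $O$ also preserve $M^\perp$. Equations (3) and (4) determine the $Q^e$ coefficient of $L(1,\tau)$ recursively, by inverting $ez+\mathrm{ad}(h\cup)$. Hence $L(1,\tau)$ preserves $M^\perp$.

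Write $L_1=L(1,\tau(Q))$, so that $L_0=L_1R$. We have
$$(z\theta+h\cup)L_1=L_1A_1,\qquad A_1=(h+\theta\tau)*_\tau,$$
and therefore $A|_{z=0}=R(0)^{-1}A_1R(0)$.

The matrix $A|_{z=0}$ converges in $Q$. The trace of $A_1$ on $M^\perp$ is a sum of some of its eigenvalues. It is therefore a formal power series algebraic over $\mathbb C\{Q\}$, and so it converges by Puiseux's theorem. It vanishes at $Q=0$. Taking determinants in the differential equation gives
$$\det(L_1|_{M^\perp})=\exp(g(Q)/z),\qquad\theta g=\operatorname{tr}(A_1|_{M^\perp}),\quad g(0)=0.$$
This determinant is tame.

The maximal minors of $R^{-1}|_{M^\perp}$ are those of $L_0^{-1}|_{M^\perp}$ multiplied by this determinant. So they are tame, and they are regular.

Fix a constant complement of $M^\perp$ in $H$. Let $\Theta(z)$ be the projection onto it along $R(z)^{-1}M^\perp$. Its entries are ratios of these minors, with a denominator equal to $1$ modulo $Q$. Hence $\Theta$ is regular and tame.

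**Step 2: divisibility by $z$.** The matrix $L_0$ maps $\ker\Theta$ into $M^\perp$, and $\mathrm{pt}\in M$. Thus $p=p\circ\Theta$.

Since $M$ is isotropic, $\Delta\in M^\perp\otimes H+H\otimes M^\perp$. Proposition 3.1(c) therefore gives
$$(\Theta(z)\otimes\Theta(-z))\,\widetilde\Delta(z,-z)=0.$$
Setting $z=0$ shows that
$$(\Theta(z)\otimes\Theta(z))\,\widetilde\Delta(z,z)=zK(z),$$
with $K$ regular and tame. Consequently,
$$U(z)=z\,(p(z)\otimes p(z))K(z).\tag{12}$$

**Step 3: contradiction.** Put $z=1/N$. By (11), (12) and Proposition 4.2(a), for $e\le N$ we have
$$U_e\le\frac CN\sum_{j=0}^eC^j\,(G^2)_{e-j}.$$
Since $G^2$ is tame, we may enlarge $C\ge1$ so that also $(G^2)_e\le C^N$ for $e\le N$.

Fix $q=1/(2C)$, and for $N>e_0$ put
$$S_N=\sum_{e\le N-e_0}q^e\,(G^2)_e(1/N).$$
All terms are nonnegative, so $S_N\ge1$. Proposition 4.2(b) gives
$$q^{e_0}S_N\ \le\ \sum_{e\le N}q^eU_e\ \le\ \frac{2C}{N}\sum_{e\le N}q^e(G^2)_e\ \le\ \frac{2C}N\Big(S_N+e_0\,q^{-e_0}2^{-N}\Big).$$
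Divide by $S_N$ and let $N\to\infty$. We obtain $q^{e_0}\le0$, a contradiction. This proves Theorem C, and with it Theorems A and B. ∎
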